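\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amscd}

\newtheorem{theorem}{Theorem}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theo]{Remark}
\newtheorem{example}[theo]{Example}
\numberwithin{equation}{section}

\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\lto}{\longrightarrow}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Nat}{\operatorname{Nat}}
\newcommand{\Perf}{\operatorname{Perf}}
\newcommand{\Cone}{\operatorname{Cone}}
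\newcommand{\id}{\operatorname{id}}
\newcommand{\wt}{\widetilde}

\title{Uniqueness of enhancement for Fukaya categories of surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the partially wrapped, wrapped and compact Fukaya categories of a surface with boundary
have unique DG enhancements. This holds over any field, for any line field, and also in the
$\bbZ/2$-graded setting. If every boundary component carries a stop, then every triangulated subcategory
of the partially wrapped category has a unique enhancement. These statements follow from two general
theorems on categories presented by exact triangles, which require neither a t-structure nor any vanishing of
negative Ext groups. We also prove uniqueness for the derived category of any graded monomial algebra.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

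A Fukaya category is defined by counting polygons with any number of sides. Its homotopy category keeps
the composition of morphisms and the class of exact triangles, and discards the higher operations. It is natural
to ask whether they can be recovered. If they can, then a mirror equivalence, or any other comparison, needs to be
established only for triangulated categories.

In the language of Bondal and Kapranov \cite{BK}, this is the question whether the triangulated Fukaya category has a
{\it unique enhancement}, that is, whether all pretriangulated DG categories with this homotopy category are
quasi-equivalent. For general triangulated categories over a field the answer is negative \cite{RV, RSV}.

There are several sources of positive results. Lunts and Orlov \cite{LO} proved uniqueness for quotients of the derived
category of an ungraded category, provided that the images of the representable modules are compact and have no negative Ext groups.
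After the work of Canonaco, Stellari, Antieau and Neeman \cite{CS, Ant, CNS} it is known for the derived categories of all abelian categories;
see \cite{CNS2} for recent developments. Other methods apply to categories with finitely many indecomposable objects or
with suitable cluster tilting objects \cite{Mu, JM}. Finally, uniqueness holds when the graded endomorphism algebra
of a generator is intrinsically formal. For the graded gentle algebras, which arise from surfaces,
intrinsic formality is studied in \cite{Op}.

These results cover some Fukaya categories of surfaces, for example those which are mirror to nodal curves, but not the general case.
The arcs on a graded surface have morphisms in degrees of both signs, and their endomorphism algebra need not be intrinsically
formal (Example \ref{nonformal}). The difficulty is greater for categories of closed curves. Already on the punctured torus the
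algebra of two generating curves carries a family of $A_\infty$-structures parametrized by the Weierstrass cubics \cite{LPe}.

In this paper we answer the question for all surfaces with boundary. Let $k$ be any field. We work over the graded ring $K,$
which is either $k$ or $k[u,u^{-1}]$ with $\deg u=2.$ The second choice gives $\bbZ/2$-graded categories.
Categories, functors and enhancements are $K$-linear.

\begin{theorem}\label{isurf}{\rm (=Theorem \ref{surf}).}
Let $\Sigma$ be a compact connected oriented surface with nonempty boundary, $\eta$ a line field on $\Sigma,$ and
$M\subset\partial\Sigma$ a finite, possibly empty, set of stops. Each of the following categories has a unique enhancement:
\begin{enumerate}
\item[a)] the partially wrapped Fukaya category $\cW(\Sigma,M,\eta);$
\item[b)] any full triangulated subcategory of $\cW(\Sigma,M,\eta),$ if $M$ meets every boundary component;
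\item[c)] the compact Fukaya category $\cF(\Sigma,\eta).$
\end{enumerate}
\end{theorem}

Dyckerhoff and Kapranov \cite{DK} showed how to build the category of a surface by gluing exact triangles.
Our general theorems concern arbitrary gluings of this kind. Let $A$ be the path category of a finite graded quiver modulo
relations $g_rf_r=0,$ where no arrow occurs twice among the $f_r$ and $g_r,$ and suppose that only finitely many paths are nonzero.
We say that $A$ is {\it of triangle type}. Each relation gives a three-term complex $T_r$ of representable modules.
Killing $T_r$ makes $f_r$ and $g_r$ two sides of an exact triangle.

\begin{theorem}\label{iquot}{\rm (=Theorem \ref{quot}).}
Let $A$ be of triangle type and let $L\subset\Perf(A)$ be any thick subcategory containing all $T_r.$ Then $\Perf(A)/L,$
its idempotent completion, and the quotient of $D(A)$ by the localizing subcategory generated by $L$ have unique enhancements.
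\end{theorem}

\begin{theorem}\label{isub}{\rm (=Theorem \ref{sub}).}
Let $A$ and $L$ be as above and let $\cT\subset\Perf(A)/L$ be a full triangulated subcategory. Assume that
$\dim_k\Hom(t,q)<\infty$ for all $t\in\cT$ and $q\in\Perf(A)/L.$ Then $\cT$ has a unique enhancement.
\end{theorem}

Section 1 fixes notation and Section 2 lists the results. The main technical statement is Proposition \ref{mainprop}
in Section 3. It says that an exact functor on $\Perf(A)$ which kills the $T_r$ agrees with a DG functor on all objects and on all
morphisms out of representable modules. A single exact triangle can always be lifted to the DG level, and different
triangles share only objects, so that the lifts can be chosen independently. To compare the two functors on an arbitrary object we use a
Mayer--Vietoris presentation, of the kind introduced by Waldhausen \cite{Wa}. A comparison of the same form was obtained in
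\cite[Prop.~3.4]{LO} from the vanishing of negative Ext groups. In Section 5 we deduce Theorem \ref{iquot} from it by the argument with
fractions of \cite[Lemma~6.3]{LO}.

An enhancement of a subcategory gives no obvious control of the ambient category. In Section 4 we show that, under a finiteness
assumption, it determines an exact functor on the ambient category with values in DG modules (Proposition \ref{ext}).
This allows us to prove Theorem \ref{isub} in Section 6. Surfaces are treated in Section 7. In Section 8 we prove uniqueness for
graded monomial algebras (Theorem \ref{mon}).

We do not treat closed surfaces, and we do not prove strong uniqueness: the quasi-equivalences that we construct are not claimed to be
isomorphic, as functors, to the given exact equivalences.

\section{DG categories, modules, and quotients}

We refer to \cite{Ke} for DG categories and their modules. Every graded $K$-module is free, so every DG $K$-module is homotopy equivalent
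to a direct sum of shifts of $K.$ The symbol $\otimes$ means $\otimes_K.$ A triangulated category is $K$-linear if the graded spaces
$\Hom^*(X,Y)=\bigoplus_n\Hom(X,Y[n])$ are $K$-modules and composition is bilinear. These spaces form a graded category, and an exact functor
induces a functor of graded categories. Isomorphisms between exact functors are required to be compatible with the shift.
Composition is written from right to left.

Let $\cA$ be a small DG category. We write $P_v=\Hom_{\cA}(-,v)$ for the representable right modules, $\cD(\cA)$ for the DG category of
h-projective modules, $D(\cA)=H^0(\cD(\cA))$ for the derived category, and $\Perf(\cA)\subset D(\cA)$ for the thick subcategory generated by the $P_v.$
A graded category is regarded as a DG category with zero differential.

A DG functor $\cA\to\cD(\cC)$ extends, by tensor product over $\cA,$ to a DG functor $\cD(\cA)\to\cD(\cC)$ that preserves direct sums.
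We use the same letter for the functor, its extension, and the induced functor $D(\cA)\to D(\cC).$ In particular a DG functor
$j:\cA\to\cB$ gives an extension of scalars $j^*:D(\cA)\to D(\cB).$ When $j$ is a quasi-equivalence we use $j^*$ to identify the two derived categories.

If $\cC$ is pretriangulated, we regard $H^0(\cC)$ as a triangulated subcategory of $D(\cC).$ The modules isomorphic in $D(\cC)$ to representable ones form
a full DG subcategory $\overline{\cC}\subset\cD(\cC),$ and the Yoneda functor $\cC\to\overline{\cC}$ is a quasi-equivalence.

\begin{theo}[{\cite[Section 4]{Ke}, \cite[Section 1]{LO}}]\label{keller}
Let $\cC$ be a pretriangulated DG category and $\cB\subset\cC$ a small full DG subcategory.
\begin{enumerate}
\item[a)] If $H^0(\cC)$ is idempotent complete and is generated by $\cB$ as a thick subcategory, then $\cC$ is quasi-equivalent to
the DG category of perfect modules in $\cD(\cB).$
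\item[b)] If $H^0(\cC)$ has direct sums and the objects of $\cB$ are compact generators, then $\cC$ is quasi-equivalent to $\cD(\cB).$
\end{enumerate}
\end{theo}

Both equivalences are given by the restricted Yoneda functor, so they are $K$-linear.

\begin{theo}[{\cite{Ne}}]\label{neeman}
Let $L\subset\Perf(\cA)$ be a thick subcategory and $\overline L\subset D(\cA)$ the localizing subcategory that it generates.
Every $X\in D(\cA)$ has a functorial morphism $X\to\ell X$ with $\ell X\in L^{\perp}$ and with cone in $\overline L,$ and $\ell$ identifies
$D(\cA)/\overline L$ with $L^{\perp}.$ This category is compactly generated, and its subcategory of compact objects is the idempotent
completion of $\Perf(\cA)/L.$
\end{theo}

Thus any full triangulated subcategory $\cT\subset\Perf(\cA)/L$ is the homotopy category of a full DG subcategory
$\cT_{dg}\subset\cD(\cA),$ formed by the modules isomorphic to $\ell X$ with $X$ in the preimage of $\cT.$ We call $\cT_{dg}$ the {\it standard enhancement}.

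\section{Categories of triangle type and formulation of main results}

\begin{defi}
An enhancement of a triangulated category $\cT$ is a pretriangulated DG category $\cC$ together with an exact equivalence
$\varepsilon:\cT\to H^0(\cC).$ We say that $\cT$ has a unique enhancement if enhancements exist and all the DG categories
$\cC$ occurring in them are quasi-equivalent.
\end{defi}

A {\it graded quiver} $Q$ is a quiver whose arrows have integer degrees. We denote its $K$-linear path category by $KQ.$

\begin{defi}\label{type}
A graded category $A=KQ/I$ is of triangle type if
\begin{enumerate}
\item[a)] the graded quiver $Q$ is finite, and only finitely many paths lie outside $I;$
\item[b)] the ideal $I$ is generated by paths $g_rf_r$ of length two, $r\in R,$ and the arrows $f_r, g_r$ $(r\in R)$ are pairwise distinct.
\end{enumerate}
\end{defi}

Write $f_r:x_r\to y_r$ and $g_r:y_r\to z_r.$ We denote by $T_r\in\Perf(A)$ the total module of the complex
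$$
P_{x_r}[-\deg f_r]\stackrel{f_r}{\lto}P_{y_r}\stackrel{g_r}{\lto}P_{z_r}[\deg g_r].
$$
The set $R$ may be empty, so the path category of a finite acyclic graded quiver is of triangle type.

\begin{theo}\label{quot}
Let $A$ be of triangle type and let $L\subset\Perf(A)$ be a thick subcategory containing all $T_r.$ Then $\Perf(A)/L,$
its idempotent completion, and $D(A)/\overline L$ have unique enhancements.
\end{theo}

\begin{theo}\label{sub}
Let $A$ and $L$ be as in Theorem \ref{quot} and let $\cT\subset\Perf(A)/L$ be a full triangulated subcategory. Assume that
$\dim_k\Hom(t,q)<\infty$ for all $t\in\cT$ and $q\in\Perf(A)/L.$ Then $\cT$ has a unique enhancement. More precisely, for any
enhancement $(\cC,\varepsilon)$ there is a quasi-equivalence $F:\cT_{dg}\to\overline{\cC}$ with $F(t)\cong\varepsilon(t)$ for all $t\in\cT.$
\end{theo}

Here $\cT$ need not be thick or finitely generated. The categories in the next statement are recalled in Section \ref{fuk}.

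\begin{theo}\label{surf}
Let $\Sigma$ be a compact connected oriented surface with nonempty boundary, $\eta$ a line field, and $M\subset\partial\Sigma$ a finite set.
Each of the following categories has a unique enhancement:
\begin{enumerate}
\item[a)] $\cW(\Sigma,M,\eta);$
\item[b)] any full triangulated subcategory of $\cW(\Sigma,M,\eta),$ if $M$ meets every boundary component;
\item[c)] $\cF(\Sigma,\eta).$
\end{enumerate}
\end{theo}

A graded category $\Lambda=KQ/I$ is {\it monomial} if $I$ is generated by paths of length at least two. No finiteness is assumed.
For a nonzero path $p:v\to w$ let $N_p\subset P_w$ be the submodule generated by $p,$ with zero differential.

\begin{theo}\label{mon}
Let $\Lambda$ be a graded monomial category. Then $D(\Lambda)$ has a unique enhancement. So does $\Perf(\Lambda),$ provided that one of
the following conditions holds:
\begin{enumerate}
\item[a)] all the modules $N_p$ are perfect;
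\item[b)] all the spaces $\Hom^n_{\Lambda}(v,w)$ are finite-dimensional over $k.$
\end{enumerate}
\end{theo}

\begin{example}\label{nonformal}
These theorems are not statements about intrinsic formality. Take $K=k$ and a quiver consisting of a path $a_n\cdots a_1,$ $n\ge3,$ with distinct vertices and one more
arrow $b$ parallel to this path. Impose the relations $a_{i+1}a_i=0$ and let $\deg b=2-n+\sum\deg a_i.$ The result is a gentle algebra, coming from an annulus.
The rule $m_n(a_n,\dots,a_1)=b$ defines a minimal $A_\infty$-structure on it. This structure is not formal, because there are no nonzero morphisms parallel to
a proper subpath of length at least two, so no $A_\infty$-isomorphism can remove $m_n.$ By Theorem \ref{mon} the two algebras have inequivalent
triangulated categories of perfect modules.
\end{example}

\section{Preliminary lemmas and propositions}

We begin with a cofibrant model for relations without overlaps. It is a case of Anick's theory of strongly free sets \cite{An}, and we include a proof.

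\begin{lemma}\label{model}
Let $Q$ be a graded quiver whose arrows are divided into two disjoint classes, the first and the second. Let $R$ be a set of paths $r=gf,$
with $f$ of the first class and $g$ of the second. For every $r\in R$ let $w_r$ be either zero or a path $f'g',$ with $f'$ of the first class and $g'$ of the second,
having the same ends and degree as $r.$ Put $B=KQ/(r-w_r)_{r\in R}.$ Let $\wt B$ be obtained from $KQ$ by freely adjoining morphisms $h_r$ with
$dh_r=r-w_r.$ Then
\begin{enumerate}
\item[a)] the projection $\wt B\to B$ is a quasi-equivalence;
\item[b)] for any DG category $\cC,$ every graded functor $B\to H^*(\cC)$ is induced by a DG functor $\wt B\to\cC.$
\end{enumerate}
\end{lemma}

\begin{proof}
a) A basis of $\wt B$ over $K$ is given by the words in the arrows and the $h_r.$ Call the number of letters $h_r$ in a word its height.
The differential lowers the height by one, and the homology in height zero is $B.$ We have to show that there is no homology in positive height.

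Expand a word to a path in $Q$ by replacing each $h_r$ with $r.$ An inversion in a path is a pair formed by an arrow of the first class and an arrow of the
second class that is traversed later. Filter $\wt B$ by the number of inversions in the expansion. Replacing $r$ with a nonzero $w_r$ lowers this number. So we get
an exhaustive increasing filtration by subcomplexes, bounded below, and in the associated graded complex $dh_r=r.$

The associated graded complex is a direct sum over the paths $p$ in $Q.$ The occurrences of elements of $R$ in $p$ are pairwise disjoint, since the two classes of arrows are disjoint.
Hence the summand of $p$ is a tensor product of complexes $Kh_r\stackrel{\sim}{\to}Kr,$ one for each occurrence. It is acyclic if there is an occurrence, and
it lies in height zero otherwise. This proves a).

b) Choose cocycles representing the images of the arrows. The image of $r-w_r$ is then a coboundary, and we send $h_r$ to any primitive of it.
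\end{proof}

For the rest of this section $A=KQ/I$ is of triangle type. Lemma \ref{model} applies to $A,$ with $w_r=0$ and with the $f_r$ forming the first class.
We identify $D(\wt A)$ with $D(A).$

By a {\it piece} of $A$ we mean either a relation $r\in R$ or an arrow which occurs in no relation. Every arrow belongs to exactly one piece.
To a piece $s$ we attach the graded category $A_s$ given by
$$
x\stackrel{f}{\lto}y\stackrel{g}{\lto}z,\quad gf=0,\qquad\text{or by}\qquad x\stackrel{f}{\lto}y,
$$
respectively. Here $x,y,z$ are distinct objects and the arrows have the degrees that they have in $A.$ There is an evident functor $j_s:A_s\to A,$ which need not be
injective on objects. It lifts to a DG functor $\wt A_s\to\wt A.$ If $s$ is a relation we write $T\in\Perf(A_s)$ for its total module, so that $j_s^*T=T_s.$

\begin{lemma}\label{piece}
Let $s$ be a piece, $\cC$ a small DG category, and $\Phi:\Perf(A_s)\to D(\cC)$ an exact functor. If $s$ is a relation, assume that $\Phi(T)=0.$
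Then there are a DG functor $F_s:\wt A_s\to\cD(\cC)$ with $F_s(i)=\Phi(P_i)$ for all objects $i,$ and an isomorphism
$\theta^s:F_s\to\Phi$ of functors on $\Perf(A_s)$ which is the identity on every $P_i.$
\end{lemma}

\begin{proof}
Replacing the representable modules by their shifts, we may assume that the arrows have degree zero. Put $C=\Cone(f:P_x\to P_y),$ and let
$\cS\subset\Perf(A_s)$ be the thick subcategory generated by $P_x$ and $P_y.$

The category $\cS$ is the category of perfect modules over the quiver $x\to y.$ Such a module is quasi-isomorphic to a map between two finitely generated graded $K$-modules
with zero differential, and a map of this kind is a direct sum of an isomorphism and a zero map. Hence every object of $\cS$ is a finite direct sum of shifts of $P_x,$ $P_y$ and $C.$
The graded morphisms between these three objects are spanned over $K$ by the identities and by the three maps of the triangle
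\begin{equation}\label{tri}
P_x\lto P_y\lto C\lto P_x[1].
\end{equation}

Choose a closed morphism $\wt f:\Phi(P_x)\to\Phi(P_y)$ representing $\Phi(f).$ Since $\Phi$ is exact, there is an isomorphism $\alpha:\Cone(\wt f)\to\Phi(C)$ in $D(\cC)$
such that $(\id,\id,\alpha)$ maps the standard triangle of $\wt f$ to the image of (\ref{tri}). By the description of $\cS,$ for any DG functor $F_s$ with $F_s(f)=\wt f$ the triple
$(\id,\id,\alpha)$ defines an isomorphism $F_s|_{\cS}\to\Phi|_{\cS}.$ If $s$ is a single arrow, this finishes the proof.

Let $s$ be a relation. Then $T$ is, up to shift, the cone of the morphism $c:C\to P_z$ induced by $g.$ Hence $\Phi(c)$ is invertible. Choose a closed morphism
$$
\gamma:\Cone(\wt f)\lto\Phi(P_z)
$$
representing $\Phi(c)\alpha.$ Its components are a closed morphism $\wt g:\Phi(P_y)\to\Phi(P_z)$ and a null-homotopy of $\wt g\wt f.$ Together with $\wt f$ they define
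a DG functor $F_s:\wt A_s\to\cD(\cC),$ and $F_s(c)=\gamma.$ In particular $F_s(T)=0.$

The module $T$ is acyclic at $x$ and at $y,$ so $\Hom^*(\cS,T)=0.$ Since $\cS$ and $T$ generate $\Perf(A_s),$ every object $X$ receives a functorial morphism $X'\to X$
with $X'\in\cS$ and with cone in the thick subcategory generated by $T.$ Both $F_s$ and $\Phi$ invert this morphism. So the isomorphism on $\cS$ extends to an isomorphism
$\theta^s$ on $\Perf(A_s).$ For $X=P_z$ the morphism $X'\to X$ is $c,$ and therefore $\theta^s_{P_z}=\Phi(c)\,\alpha\,\gamma^{-1}=\id.$
\end{proof}

The next lemma is the Mayer--Vietoris presentation. For $X\in\Perf(A)$ let $X|_s$ be the restriction of $X$ along $j_s.$ For an object $i$ of $A_s$ let
$e_{s,i}:X(j_si)\otimes P_i\to X|_s$ be the evaluation morphism.

\begin{lemma}\label{mv}
Let $X\in\Perf(A).$ The modules $X|_s$ are perfect, and there is an exact triangle
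\begin{equation}\label{MV}
\bigoplus_{s,i}X(j_si)\otimes P_{j_si}\stackrel{\delta}{\lto}
\bigoplus_{v}X(v)\otimes P_v\ \oplus\ \bigoplus_s j_s^*(X|_s)\stackrel{e}{\lto}X\lto
\end{equation}
in $\Perf(A).$ The restriction of $\delta$ to the summand $(s,i)$ has two components: the identity map to the summand $v=j_si,$ and $-j_s^*(e_{s,i}).$
On $X(v)\otimes P_v$ the morphism $e$ is the evaluation.
\end{lemma}

\begin{proof}
Let $E,$ $V$ and $W$ be the graded $K$-modules spanned by the vertices, the arrows and the relations. Consider the complex of graded bimodules
\begin{equation}\label{bar}
0\lto A\otimes_E W\otimes_E A\lto A\otimes_E V\otimes_E A\lto A\otimes_E A\lto A\lto0,
\end{equation}
where $[gf]\mapsto g[f]+[g]f$ and $[a]\mapsto a\otimes1-1\otimes a.$ This is Bardzell's resolution \cite{Ba}, and its exactness is easy to check in our case.
The complex is a direct sum over the paths $p$ in $Q.$ If $p$ contains no relation, its summand is the augmented chain complex of a subdivided segment.
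If $p$ contains exactly one occurrence of a relation, the summand is an exact complex $K\to K^2\to K.$ If $p$ contains two occurrences, they have no arrow in common, so the summand is zero.

All terms of (\ref{bar}) are projective as left modules. Tensoring with $X$ and totalizing, we get a quasi-isomorphism $R(X)\to X.$ Up to shifts of the summands,
$R(X)$ is the total module of
$$
\bigoplus_{r\in R}X(z_r)\otimes P_{x_r}\lto\bigoplus_{a:\,v\to w}X(w)\otimes P_v\lto\bigoplus_vX(v)\otimes P_v.
$$
The same construction over $A_s$ gives a resolution $R_s(X|_s)\to X|_s.$ By condition a) of Definition \ref{type} all $X(v)$ are perfect over $K.$ Hence $X|_s$ is perfect, and
$j_s^*(X|_s)$ is represented by $j_s^*R_s(X|_s).$

There is a natural map $j_s^*R_s(X|_s)\to R(X).$ It identifies the summands indexed by arrows and relations with the summands of $R(X)$ that belong to the piece $s,$
and it maps the summand of an object $i$ identically to that of $j_si.$ Each arrow and each relation belongs to exactly one piece. Therefore the sequence
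$$
0\to\bigoplus_{s,i}X(j_si)\otimes P_{j_si}\to\bigoplus_vX(v)\otimes P_v\oplus\bigoplus_sj_s^*R_s(X|_s)\to R(X)\to0
$$
is exact, and it gives (\ref{MV}).
\end{proof}

\begin{prop}\label{mainprop}
Let $A$ be of triangle type, $\cC$ a small DG category, and $\Phi:\Perf(A)\to D(\cC)$ an exact functor with $\Phi(T_r)=0$ for all $r\in R.$
Then there are a DG functor $F:\cD(\wt A)\to\cD(\cC),$ preserving direct sums and satisfying $F(P_v)=\Phi(P_v),$ and isomorphisms
$\theta_X:F(X)\to\Phi(X)$ for all $X\in\Perf(A),$ such that the diagram
\begin{equation}\label{square}
\begin{CD}
F(P_v)[n] @>{F(\xi)}>> F(X)\\
@| @VV{\theta_X}V\\
\Phi(P_v)[n] @>{\Phi(\xi)}>> \Phi(X)
\end{CD}
\end{equation}
commutes for every vertex $v,$ every $n\in\bbZ$ and every morphism $\xi:P_v[n]\to X.$
\end{prop}

\begin{proof}
{\bf Step 1.} Apply Lemma \ref{piece} to each functor $\Phi j_s^*.$ We get DG functors $F_s$ and isomorphisms $\theta^s.$ The category $\wt A$ is freely generated
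by the arrows and the $h_r.$ Each generator comes from exactly one $\wt A_s,$ and its differential is computed there. Hence the $F_s$ define a DG functor
$F:\wt A\to\cD(\cC)$ with $F(v)=\Phi(P_v).$ We extend it to $\cD(\wt A).$ Since $Fj_s^*\cong F_s,$ we may regard $\theta^s$ as an isomorphism $Fj_s^*\to\Phi j_s^*.$

\noindent{\bf Step 2.} Every $U\in\Perf(K)$ is a finite direct sum of shifts of $K.$ So for each vertex $v$ there is a unique isomorphism
$$
\theta^v_U:F(U\otimes P_v)\lto\Phi(U\otimes P_v)
$$
of functors of $U$ which is the identity for $U=K.$ By uniqueness, the value of $\theta^s$ on $U\otimes P_i$ is $\theta^{j_si}_U.$

\noindent{\bf Step 3.} Let $X\in\Perf(A),$ and write (\ref{MV}) as $G_1\stackrel{\delta}{\to}G_0\stackrel{e}{\to}X.$ The isomorphisms $\theta^v$ and $\theta^s$ on the summands give
isomorphisms $\theta_1:F(G_1)\to\Phi(G_1)$ and $\theta_0:F(G_0)\to\Phi(G_0).$ In the diagram
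$$
\begin{CD}
F(G_1) @>{F(\delta)}>> F(G_0) @>{F(e)}>> F(X)\\
@V{\theta_1}VV @V{\theta_0}VV @VV{\theta_X}V\\
\Phi(G_1) @>{\Phi(\delta)}>> \Phi(G_0) @>{\Phi(e)}>> \Phi(X)
\end{CD}
$$
the left square commutes. This is clear for the identity components of $\delta.$ For the components $j_s^*(e_{s,i})$ it follows from Step 2 and the naturality of $\theta^s.$
Both rows are parts of exact triangles, so there is an isomorphism $\theta_X$ completing the diagram.

\noindent{\bf Step 4.} A morphism $\xi:P_v[n]\to X$ corresponds to a morphism $\xi':K[n]\to X(v),$ and $\xi$ is the composite of
$\xi'\otimes\id:P_v[n]\to X(v)\otimes P_v$ with $e.$ Thus (\ref{square}) follows from the naturality of $\theta^v$ and the right square in Step 3.
\end{proof}

\section{Extension of an enhancement to an ambient category}

The results of this section do not involve quivers. The representability argument in Step 1 below is the one of \cite[Lemma 2.14]{CKN}. What we need in addition is that the resulting
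functor is exact.

\begin{prop}\label{ext}
Let $\cU$ be an essentially small triangulated category and $\cT\subset\cU$ a full triangulated subcategory such that $\dim_k\Hom(t,q)<\infty$ for all $t\in\cT,$ $q\in\cU.$
Let $(\cC,\varepsilon)$ be an enhancement of $\cT.$ Then there is an exact functor $\Psi:\cU\to D(\cC)$ whose restriction to $\cT$ is isomorphic to $\varepsilon.$
\end{prop}

\begin{proof}
We may assume that $\cC$ and $\cT$ are small, and we identify $\cT$ with $H^0(\cC)\subset D(\cC).$ For $X\in D(\cC)$ and $q\in\cU$ consider the functors
$$
h_X=\Hom_{D(\cC)}(-,X)|_{\cT},\qquad H_q=\Hom_{\cU}(-,q)|_{\cT}.
$$

\noindent{\bf Step 1.} The $k$-linear dual $H_q^{\vee}$ is a homological functor on $\cT.$ So it is a filtered colimit of functors $\Hom(t,-),$ and is flat as a $\cT$-module.
Since $H_q$ has finite-dimensional values,
$$
\Nat(h_X,H_q)\cong(h_X\otimes_{\cT}H_q^{\vee})^{\vee}.
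$$
The right hand side is a cohomological functor of $X$ which sends direct sums to products. By Brown representability \cite{Ne2} there is an object $\Psi(q)\in D(\cC)$ with
\begin{equation}\label{rep}
\Hom_{D(\cC)}(X,\Psi(q))\cong\Nat(h_X,H_q)\qquad\text{for all }X\in D(\cC).
\end{equation}
In particular $h_{\Psi(q)}=H_q,$ and a morphism to $\Psi(q)$ is determined by its effect on the functors $h.$ Formula (\ref{rep}) makes $\Psi$ a $K$-linear functor commuting with the shift.
For $t\in\cT$ the natural morphism $t\to\Psi(t)$ induces an isomorphism $h_t\to h_{\Psi(t)}.$ It is an isomorphism, because $\cT$ generates $D(\cC).$

It remains to prove exactness. Let
$$
q_1\stackrel{a}{\lto}q_2\stackrel{b}{\lto}q_3\stackrel{c}{\lto}q_1[1]
$$
be an exact triangle in $\cU,$ and put $H_n=H_{q_n}.$ Complete $\Psi(a)$ to an exact triangle
$$
\Psi(q_1)\stackrel{\Psi(a)}{\lto}\Psi(q_2)\stackrel{i}{\lto}C\stackrel{p}{\lto}\Psi(q_1)[1]
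$$
in $D(\cC).$ The functor $h_C$ has finite-dimensional values. We are going to construct a natural transformation $\psi:H_3\to h_C$ such that
\begin{equation}\label{psi}
\psi\circ b=i\ \text{ on }H_2,\qquad p\circ\psi=c\ \text{ on }H_3.
\end{equation}

\noindent{\bf Step 2.} We first solve this problem on the full subcategory $J\subset\cT$ formed by finitely many objects. Put
$$
s_2=\bigoplus_{t\in J}H_2(t)\otimes_k t,\qquad s'=\bigoplus_{t\in J}H_3(t)\otimes_k t.
$$
These objects of $\cT$ come with evaluation morphisms $e_2:s_2\to q_2$ and $e':s'\to q_3.$ For $t\in J$ there are tautological linear maps
$\lambda_t:H_2(t)\to\Hom(t,s_2)$ and $\lambda'_t:H_3(t)\to\Hom(t,s')$ with $e_2\lambda_t(y)=y$ and $e'\lambda'_t(x)=x.$ The morphism $(be_2,e'):s_2\oplus s'\to q_3$ annihilates
$$
\lambda'_t(xm)-\lambda'_{t'}(x)m\qquad\text{and}\qquad\lambda_t(y)-\lambda'_t(by)
$$
for all $m:t\to t'$ in $J,$ $x\in H_3(t')$ and $y\in H_2(t).$ Let $m,x,y$ run through bases. We obtain finitely many morphisms from objects of $J$ to $s_2\oplus s'.$
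Let $s_3\in\cT$ be the cone of the induced morphism from the direct sum of their sources. Then $(be_2,e')$ factors through a morphism $e_3:s_3\to q_3.$

Denote by $b':s_2\to s_3$ the natural morphism and by $\sigma_t:H_3(t)\to\Hom(t,s_3)$ the maps induced by $\lambda'_t.$ By construction $\sigma$ is natural on $J,$ and
$$
e_3b'=be_2,\qquad e_3\sigma_t(x)=x,\qquad\sigma_t(by)=b'\lambda_t(y).
$$
Complete $b'$ to an exact triangle in $\cT,$ and $(e_2,e_3)$ to a morphism of triangles in $\cU$:
$$
\begin{CD}
s_1 @>{a'}>> s_2 @>{b'}>> s_3 @>{c'}>> s_1[1]\\
@V{e_1}VV @V{e_2}VV @V{e_3}VV @VV{e_1[1]}V\\
q_1 @>{a}>> q_2 @>{b}>> q_3 @>{c}>> q_1[1].
\end{CD}
$$
The upper row is also exact in $D(\cC).$ By (\ref{rep}) we may view $e_1$ and $e_2$ as morphisms to $\Psi(q_1)$ and $\Psi(q_2),$ and then $\Psi(a)e_1=e_2a'.$
Hence there is $\chi:s_3\to C$ with $\chi b'=ie_2$ and $p\chi=e_1[1]c'.$ Put $\psi_t(x)=\chi\sigma_t(x).$ This is natural on $J,$ and
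$$
\psi_t(by)=\chi b'\lambda_t(y)=iy,\qquad p\,\psi_t(x)=e_1[1]c'\sigma_t(x)=ce_3\sigma_t(x)=cx.
$$

\noindent{\bf Step 3.} The product $\prod_{t\in\cT}\Hom_k(H_3(t),h_C(t))$ of finite-dimensional spaces is linearly compact. Naturality on $J$ and the equations (\ref{psi}) on $J$
define a closed affine subspace of it. By Step 2 these subspaces have the finite intersection property. So they have a common point $\psi.$

By the five lemma $\psi$ is an isomorphism. By (\ref{rep}) its inverse comes from a morphism $\varphi:C\to\Psi(q_3),$ and $\varphi$ is invertible since $\cT$ generates $D(\cC).$
The equalities $\varphi i=\Psi(b)$ and $\Psi(c)\varphi=p$ hold on the functors $h$ by (\ref{psi}), hence they hold in $D(\cC)$ by (\ref{rep}).
Thus $\Psi$ sends our triangle to an exact one.
\end{proof}

\section{Proof of Theorem \ref{quot}}

Put $\cU=\Perf(A)/L$ and let $\pi:\Perf(A)\to\cU$ be the quotient functor. We realize the standard enhancement $\cU_{dg}$ inside $\cD(\wt A).$
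We will prove a more precise statement, which applies to all exact functors.

\begin{theo}\label{precise}
Let $A$ and $L$ be as in Theorem \ref{quot}, let $\cC$ be a small DG category, and let $\Psi:\cU\to D(\cC)$ be an exact functor.
Then there is a DG functor $\overline F:\cU_{dg}\to\cD(\cC)$ such that
\begin{enumerate}
\item $\overline F(q)\cong\Psi(q)$ for every $q\in\cU;$
\item if $\Psi$ is fully faithful, then so is $H^0(\overline F).$
\end{enumerate}
\end{theo}

\begin{proof}
(1) The functor $\Phi=\Psi\pi$ kills all $T_r.$ Let $F$ and $\theta_X$ be given by Proposition \ref{mainprop}. For $X\in L$ we have $F(X)\cong\Phi(X)=0.$
Since $F$ preserves direct sums, it kills $\overline L.$ So it inverts the morphisms $X\to\ell X$ of Theorem \ref{neeman}.
Let $\overline F$ be the restriction of $F$ to $\cU_{dg}.$ Then $H^0(\overline F)\pi\cong F$ on $\Perf(A).$ Every object of $\cU$ has the form $\pi(X),$ and (1) follows.

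(2) We argue as in \cite[Lemma 6.3]{LO}. Identify $\overline F(\pi P_v)$ with $F(P_v)=\Psi(\pi P_v).$ A morphism $\varphi:\pi P_v[n]\to\pi P_w$ is a fraction $\pi(\zeta)^{-1}\pi(\xi),$ where
$$
P_v[n]\stackrel{\xi}{\lto}X\stackrel{\zeta}{\longleftarrow}P_w
$$
are morphisms in $\Perf(A)$ and $\zeta$ has cone in $L.$ Applying (\ref{square}) to $\xi$ and to $\zeta,$ we get
$$
H^0(\overline F)(\varphi)=F(\zeta)^{-1}F(\xi)=\Phi(\zeta)^{-1}\theta_X\,\theta_X^{-1}\Phi(\xi)=\Psi(\varphi).
$$
Thus $H^0(\overline F)$ is bijective on the graded morphisms between the objects $\pi P_v.$ These objects generate $\cU$ as a thick subcategory. Since $H^0(\overline F)$ is exact, it is fully faithful.
\end{proof}

Now let $(\cC,\varepsilon)$ be an enhancement of $\cU.$ Apply Theorem \ref{precise} to $\Psi=\varepsilon.$ By (1) the functor $\overline F$ takes values in $\overline{\cC}$ and is essentially surjective
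on homotopy categories. By (2) it is a quasi-equivalence. So $\cU$ has a unique enhancement.

Let $(\cC,\varepsilon)$ be an enhancement of the idempotent completion of $\cU,$ or of $D(A)/\overline L.$ The objects of $\varepsilon(\cU)$ form a full DG subcategory $\cB\subset\cC,$ which is an enhancement of $\cU.$
So $\cB$ is quasi-equivalent to $\cU_{dg}.$ By Theorems \ref{keller} and \ref{neeman}, $\cC$ is quasi-equivalent to the DG category of perfect modules over $\cU_{dg}$ in the first case, and to $\cD(\cU_{dg})$ in the second.
This proves Theorem \ref{quot}.

\section{Proof of Theorem \ref{sub}}

In the presence of finiteness it is enough to know a functor on objects.

\begin{lemma}\label{objects}
Let $\cT$ be a triangulated category whose spaces $\Hom(X,Y)$ are finite-dimensional over $k.$ Let $G:\cT\to\cT$ be an exact functor with $G(X)\cong X$ for every $X.$ Then $G$ is an equivalence.
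\end{lemma}

\begin{proof}
Let $f:X\to Y$ be a nonzero morphism with cone $Z.$ The map $\Hom(X,X)\to\Hom(X,Y)$ is nonzero, so the long exact sequence gives
$$
\dim_k\Hom(X,Z)<\dim_k\Hom(X,Y)+\dim_k\Hom(X,X[1]).
$$
If $G(f)=0,$ then $Z\cong G(Z)\cong G(Y)\oplus G(X)[1]\cong Y\oplus X[1],$ which contradicts this inequality. Hence $G$ is faithful. The spaces
$\Hom(X,Y)$ and $\Hom(GX,GY)$ have the same dimension, so $G$ is full. It is essentially surjective by assumption.
\end{proof}

Let $\cT\subset\cU=\Perf(A)/L$ be as in Theorem \ref{sub} and let $(\cC,\varepsilon)$ be an enhancement of $\cT.$ By Proposition \ref{ext} the functor $\varepsilon$ extends to an exact functor
$\Psi:\cU\to D(\cC).$ By Theorem \ref{precise} (1) there is a DG functor $\overline F:\cU_{dg}\to\cD(\cC)$ that agrees with $\Psi$ on objects. In particular
$\overline F(t)\cong\varepsilon(t)$ for $t\in\cT.$ So $\overline F$ restricts to a DG functor
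$$
F:\cT_{dg}\lto\overline{\cC}.
$$
Lemma \ref{objects} applies to $G=\varepsilon^{-1}H^0(F)$ and shows that $F$ is a quasi-equivalence. This proves Theorem \ref{sub}.

\section{Applications to Fukaya categories of surfaces}\label{fuk}

Let $(\Sigma,M,\eta)$ be as in Theorem \ref{surf}. Haiden, Katzarkov and Kontsevich \cite{HKK} attach to it an $A_\infty$-category over $k$ whose objects are the graded arcs of a full arc system.
We extend scalars to $K$ and denote by $\cW(\Sigma,M,\eta)$ the triangulated category of perfect modules. This is the partially wrapped Fukaya category. For $M=\varnothing$ it is the wrapped Fukaya category.
For $K=k[u,u^{-1}]$ and an orientable line field we get the usual $\bbZ/2$-graded categories.

We use the following two facts from \cite[Section 3]{HKK}; see also \cite{LP}. They are proved there over $k,$ and they are preserved by extension of scalars.
\begin{enumerate}
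\item[(F1)] If $M$ meets every boundary component, then $\cW(\Sigma,M,\eta)\cong\Perf(\Lambda),$ where $\Lambda$ is a homologically smooth graded gentle algebra with finitely many nonzero paths.
\item[(F2)] If $M\subset M',$ then $\cW(\Sigma,M,\eta)$ is the idempotent completion of the quotient of $\cW(\Sigma,M',\eta)$ by the thick subcategory generated by the boundary arcs around the stops in $M'\setminus M.$
\end{enumerate}

Graded closed curves with local systems of finite rank are objects of the category in (F1). They generate a thick subcategory $\cF(\Sigma,\eta),$ which we call the compact Fukaya category.
Other conventions admit fewer curves or local systems, and the argument below applies to them as well.

Of the definition of a gentle algebra $\Lambda=KQ/I$ we need only the following part. The quiver $Q$ is finite, $I$ is generated by paths of length two, and for each arrow $a$ there is at most
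one arrow $b$ with $ba\in I$ and at most one arrow $c$ with $ac\in I.$

\begin{lemma}\label{gentle}
Let $\Lambda$ be as in {\rm (F1)}. Then $\Perf(\Lambda)\cong\Perf(A)/L_0,$ where $A$ is of triangle type and $L_0$ contains all $T_r.$
\end{lemma}

\begin{proof}
Subdivide each arrow $a:v\to w$ of $Q$ by a new vertex:
$$
v\stackrel{\pi_a}{\lto}m_a\stackrel{\iota_a}{\lto}w,\qquad\deg\pi_a=\deg a,\quad\deg\iota_a=0.
$$
Let $A$ be the path category of the new quiver modulo the relations $\pi_b\iota_a=0$ for $ba\in I.$ No arrow occurs in two relations, and only finitely many paths are nonzero.
So $A$ is of triangle type. The rule $a\mapsto\iota_a\pi_a$ identifies $\Lambda$ with the full subcategory of $A$ on the old vertices.

Since $\Lambda$ is smooth, a $\Lambda$-module that is perfect over $K$ is perfect. So restriction of modules defines a functor $\rho:\Perf(A)\to\Perf(\Lambda).$
Its left adjoint, the extension of scalars, is fully faithful. Hence $\rho$ identifies $\Perf(\Lambda)$ with $\Perf(A)/L_0,$ where $L_0=\ker\rho.$

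Let $r=\pi_b\iota_a$ be a relation with middle vertex $w,$ and let $v$ be an old vertex. The module $\Hom_A(v,w)$ has a basis of nonzero paths. The map $\iota_a$ identifies $\Hom_A(v,m_a)$ with the span of those that end with $a.$
These are exactly the paths killed by $\pi_b,$ because $a$ is the only arrow with $ba\in I.$ The remaining paths map to a basis of $\Hom_A(v,m_b).$ So the sequence
$$
0\lto\Hom_A(v,m_a)\lto\Hom_A(v,w)\lto\Hom_A(v,m_b)\lto0
$$
is exact, and $\rho(T_r)=0.$
\end{proof}

\begin{proof}[Proof of Theorem \ref{surf}]
Choose $M'\supset M$ meeting every boundary component. By (F1), (F2) and Lemma \ref{gentle}, the category $\cW(\Sigma,M,\eta)$ is the idempotent completion of $\Perf(A)/L$ for a thick
subcategory $L\supset L_0.$ Thus a) follows from Theorem \ref{quot}.

If $M$ meets every boundary component, then $\cW(\Sigma,M,\eta)\cong\Perf(\Lambda)\cong\Perf(A)/L_0,$ and all the spaces $\Hom(X,Y)$ in this category are finite-dimensional over $k.$
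So b) follows from Theorem \ref{sub}. Statement c) is a special case of b).
\end{proof}

\begin{cor}
Let $\cT$ be one of the categories in Theorem \ref{surf} and let $\cC$ be a pretriangulated DG category, for example a DG category of coherent sheaves or of matrix factorizations.
If $\cT$ and $H^0(\cC)$ are equivalent as $K$-linear triangulated categories, then $\cC$ is quasi-equivalent to the natural enhancement of $\cT.$
\end{cor}

Theorem \ref{precise} and Lemma \ref{gentle} also give information about functors that are not equivalences.

\begin{cor}
Assume that $M$ meets every boundary component, and let $\cC$ be a small pretriangulated DG category. Then every exact functor $\cW(\Sigma,M,\eta)\to H^0(\cC)$ agrees on isomorphism classes of objects with
a functor induced by a DG functor to $\overline{\cC}.$
\end{cor}

\begin{remark}
Theorem \ref{surf} does not extend to enhancements over the sphere spectrum. For $K=k={\mathbb F}_p$ with $p$ odd, the wrapped category of an annulus with a suitable line field is
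$\Perf({\mathbb F}_p[x,x^{-1}])$ with $\deg x=2p-2.$ This is also the homotopy category of compact modules over the first Morava K-theory, which is an exotic model \cite[Section 2]{Sch}.
\end{remark}

\section{Graded monomial algebras}

In this section we prove Theorem \ref{mon}. The relations of a monomial category $\Lambda=KQ/I$ may overlap in arbitrary ways. Following an idea that goes back to Auslander \cite{Au},
we remove the overlaps by adjoining modules, in our case the modules $N_p.$

Define a graded quiver whose vertices are the nonzero paths $p$ of $\Lambda,$ including the trivial paths $1_v.$ Its arrows are
$$
\iota_{p,b}:pb\lto p\quad(pb\ne0),\qquad\pi_{a,p}:p\lto ap\quad(ap\ne0),
$$
where $a,b$ are arrows of $Q,$ $\deg\iota_{p,b}=0$ and $\deg\pi_{a,p}=\deg a.$ Let $B$ be its path category modulo the relations
\begin{equation}\label{reedy}
\pi_{a,p}\,\iota_{p,b}=
\begin{cases}
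\iota_{ap,b}\,\pi_{a,pb}&\text{if }apb\ne0,\\
0&\text{if }apb=0,
\end{cases}
\end{equation}
imposed whenever $ap\ne0$ and $pb\ne0.$ Lemma \ref{model} applies to $B,$ with the arrows $\iota$ in the first class and the arrows $\pi$ in the second.

\begin{lemma}\label{factor}
The Yoneda functor from $\Lambda$ to the graded category of $D(\Lambda)$ is a composite of graded functors $\Lambda\stackrel{j}{\to}B\stackrel{N}{\to}D(\Lambda)$ with $N(p)=N_p.$
\end{lemma}

\begin{proof}
Send $\iota_{p,b}$ to the inclusion $N_{pb}\subset N_p$ and $\pi_{a,p}$ to the surjection $N_p\to N_{ap}$ given by composition with $a.$ These maps satisfy (\ref{reedy}), so they define $N.$

Put $j(v)=1_v,$ and $j(a)=\iota_{1_w,a}\,\pi_{a,1_v}$ for an arrow $a:v\to w.$ For a nonzero path $p:v\to w$ let $\Pi_p:1_v\to p$ be the composite of arrows $\pi,$ and let $I_p:p\to1_w$ be the composite of arrows $\iota.$
We claim that $j(p)=I_p\Pi_p$ if $p\ne0$ in $\Lambda,$ and $j(p)=0$ otherwise. By induction it suffices to compute $j(a)I_p\Pi_p$ for a nonzero path $p$ and an arrow $a.$ Move the arrow $\pi$ of $j(a)$ to the right through
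$I_p,$ using (\ref{reedy}). At each step it has the form $\pi_{a,p'},$ where $p'$ is a final segment of $p$ of increasing length. If $ap\ne0$ we arrive at $I_{ap}\Pi_{ap}.$ If $ap=0,$ the product vanishes at the first segment with $ap'=0.$
This proves the claim, so $j$ is well defined. Finally, $Nj(a)$ is the map $P_v\to P_w$ given by $a.$
\end{proof}

\begin{proof}[Proof of Theorem \ref{mon}]
Let $(\cC,\varepsilon)$ be an enhancement of $D(\Lambda)$ and let $\cB\subset\cC$ be the full DG subcategory on the objects $\varepsilon(P_v).$ By Lemma \ref{model} the graded functor
$\varepsilon N:B\to H^*(\cC)$ is induced by a DG functor $\wt B\to\cC.$ The diagram
$$
\Lambda\stackrel{j}{\lto}B\stackrel{\sim}{\longleftarrow}\wt B\lto\cC
$$
defines a quasi-functor from $\Lambda$ to $\cC.$ By Lemma \ref{factor} it induces on cohomology the restriction of $\varepsilon$ to the representable modules. So it is a quasi-equivalence between $\Lambda$ and $\cB.$
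By Theorem \ref{keller} b), $\cC$ is quasi-equivalent to $\cD(\Lambda).$

Now let $(\cC,\varepsilon)$ be an enhancement of $\Perf(\Lambda).$ In case a) the functor $N$ takes values in $\Perf(\Lambda),$ and the same argument applies, with Theorem \ref{keller} a) at the last step.

In case b) let $\cU\subset D(\Lambda)$ be the thick subcategory generated by the $N_p.$ It contains $\cT=\Perf(\Lambda).$ The values of $N_p\subset P_w$ are finite-dimensional in each degree, so the pair $\cT\subset\cU$ satisfies the hypothesis of
Proposition \ref{ext}. Let $\Psi:\cU\to D(\cC)$ extend $\varepsilon.$ Apply the argument above to the graded functor $\Psi N:B\to H^*(\cD(\cC)).$ It shows that $\Lambda$ is quasi-equivalent to the full DG subcategory of $\cD(\cC)$ on the objects
$\Psi(P_v)\cong\varepsilon(P_v),$ hence to $\cB.$ We conclude by Theorem \ref{keller} a).
\end{proof}

\begin{cor}
Let $\Lambda$ be a graded gentle algebra. Then $D(\Lambda)$ has a unique enhancement. If $\Lambda$ has finitely many nonzero paths, or has no oriented cycle in which all consecutive pairs of arrows are relations, then
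$\Perf(\Lambda)$ has a unique enhancement.
\end{cor}

\begin{proof}
The first hypothesis implies condition b) of Theorem \ref{mon}. Assume the second one, and let $p:v\to w$ be a nonzero path whose first arrow is $a.$ The kernel of the surjection $P_v\to N_p$ is $N_c$ if there is an arrow $c$ with $ac\in I,$ and it is zero otherwise.
Repeating this, we get a resolution of $N_p$ by representable modules, which is finite by the hypothesis. So condition a) holds.
\end{proof}

\begin{thebibliography}{CNS2}

\bibitem[An]{An} D.~Anick, {\it Non-commutative graded algebras and their Hilbert series}, J. Algebra {\bf 78} (1982), 120--140.

\bibitem[Ant]{Ant} B.~Antieau, {\it On the uniqueness of $\infty$-categorical enhancements of triangulated categories}, arXiv:1812.01526.

\bibitem[Au]{Au} M.~Auslander, {\it Representation dimension of Artin algebras}, Queen Mary College Mathematics Notes, 1971.

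\bibitem[Ba]{Ba} M.~Bardzell, {\it The alternating syzygy behavior of monomial algebras}, J. Algebra {\bf 188} (1997), 69--89.

\bibitem[BK]{BK} A.~Bondal, M.~Kapranov, {\it Enhanced triangulated categories}, Mat. Sb. {\bf 181} (1990), 669--683.

\bibitem[CKN]{CKN} J.~D.~Christensen, B.~Keller, A.~Neeman, {\it Failure of Brown representability in derived categories}, Topology {\bf 40} (2001), 1339--1361.

\bibitem[CNS]{CNS} A.~Canonaco, A.~Neeman, P.~Stellari, {\it Uniqueness of enhancements for derived and geometric categories}, Forum Math. Sigma {\bf 10} (2022), e92.

\bibitem[CNS2]{CNS2} A.~Canonaco, A.~Neeman, P.~Stellari, {\it Metrics on triangulated categories and their enhancements}, arXiv:2607.12865.

\bibitem[CS]{CS} A.~Canonaco, P.~Stellari, {\it Uniqueness of dg enhancements for the derived category of a Grothendieck category}, J. Eur. Math. Soc. {\bf 20} (2018), 2607--2641.

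\bibitem[DK]{DK} T.~Dyckerhoff, M.~Kapranov, {\it Triangulated surfaces in triangulated categories}, J. Eur. Math. Soc. {\bf 20} (2018), 1473--1524.

\bibitem[HKK]{HKK} F.~Haiden, L.~Katzarkov, M.~Kontsevich, {\it Flat surfaces and stability structures}, Publ. Math. IH\'ES {\bf 126} (2017), 247--318.

\bibitem[JM]{JM} G.~Jasso, F.~Muro, {\it The derived Auslander--Iyama correspondence}, with an appendix by B.~Keller, arXiv:2208.14413.

\bibitem[Ke]{Ke} B.~Keller, {\it Deriving DG categories}, Ann. Sci. \'Ecole Norm. Sup. {\bf 27} (1994), 63--102.

\bibitem[LO]{LO} V.~Lunts, D.~Orlov, {\it Uniqueness of enhancement for triangulated categories}, J. Amer. Math. Soc. {\bf 23} (2010), 853--908.

\bibitem[LP]{LP} Y.~Lekili, A.~Polishchuk, {\it Derived equivalences of gentle algebras via Fukaya categories}, Math. Ann. {\bf 376} (2020), 187--225.

\bibitem[LPe]{LPe} Y.~Lekili, T.~Perutz, {\it Arithmetic mirror symmetry for the 2-torus}, arXiv:1211.4632.

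\bibitem[Mu]{Mu} F.~Muro, {\it Enhanced finite triangulated categories}, J. Inst. Math. Jussieu {\bf 21} (2022), 741--783.

\bibitem[Ne]{Ne} A.~Neeman, {\it The connection between the K-theory localization theorem of Thomason, Trobaugh and Yao and the smashing subcategories of Bousfield and Ravenel}, Ann. Sci. \'Ecole Norm. Sup. {\bf 25} (1992), 547--566.

\bibitem[Ne2]{Ne2} A.~Neeman, {\it The Grothendieck duality theorem via Bousfield's techniques and Brown representability}, J. Amer. Math. Soc. {\bf 9} (1996), 205--236.

\bibitem[Op]{Op} S.~Opper, {\it Hochschild cohomology of graded gentle algebras and intrinsic formality}, preprint.

\bibitem[RSV]{RSV} A.~Rizzardo, J.~Symons, M.~Van den Bergh, {\it New examples of non-unique enhancements for triangulated categories}, arXiv:2603.25117.

\bibitem[RV]{RV} A.~Rizzardo, M.~Van den Bergh, {\it A note on non-unique enhancements}, Proc. Amer. Math. Soc. {\bf 147} (2019), 451--453.

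\bibitem[Sch]{Sch} S.~Schwede, {\it The stable homotopy category has a unique model at the prime 2}, Adv. Math. {\bf 164} (2001), 24--40.

\bibitem[Wa]{Wa} F.~Waldhausen, {\it Algebraic K-theory of generalized free products}, Ann. of Math. {\bf 108} (1978), 135--256.

\end{thebibliography}

\end{document}
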